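\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stp}[2]{\smallskip\noindent\emph{Step #1 (#2).}}

\title[Soliton resolution for massless wave systems]{Soliton resolution without symmetry for massless wave systems in high space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the wave system $\partial_t^2u-\Delta u=\nabla G(u)$ in space dimension $N\geq6$, where $G$ is any smooth potential vanishing to fourth order at the origin. We prove that every solution bounded in $H^s\times H^{s-1}$, $s>N/2$, is close for all large times to the sum of a free wave and of decoupled solitons with fixed velocities. No symmetry, scaling invariance, sign condition or nondegeneracy is assumed.

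The main step is to exclude non-radiative clusters that spread sublinearly. The multipole moments of such a cluster are polynomials in time. Comparing them at $t=+\infty$ and $t=-\infty$ forces some cores of the cluster to lie at non-real points.
\end{abstract}
\maketitle

\section{Introduction}
Consider the Hamiltonian wave system on $\RR^N$, $N\geq 6$:
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=f(u),\qquad f=\nabla G,\quad G\in C^\infty(\RR^m),\quad G(u)=O(|u|^4)\text{ as }u\to0,
\end{equation}
where $u$ takes values in $\RR^m$. We write $\vec u=(u,\partial_tu)$ and $\HHH=\dot H^1\times L^2$. Fix $s>N/2$. Whatever the growth of $G$, the system is locally well-posed in $H^s\times H^{s-1}$, and it conserves the energy
$$E(\vec u)=\int\en\,dx,\qquad \en=\tfrac12|\nabla_{t,x}u|^2-G(u).$$
Let $\Sigma$ be the set of nonzero $Q\in H^s$ such that $-\Delta Q=f(Q)$. The \emph{solitons} are their Lorentz transforms
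$$Q_\ell(t,x)=Q\big((I-\ell\otimes\ell)^{-1/2}(x-t\ell)\big),\qquad Q\in\Sigma,\quad|\ell|<1.$$
They exist for instance when $f(u)=u^3-u^5$ or $f(u)=u-\sin u$ (see the zero mass case in \cite{BL}). In general the structure of $\Sigma$ is unknown.

The soliton resolution conjecture asserts that a bounded solution splits, as $t\to+\infty$, into solitons and a free wave. Most of what is known for wave equations concerns the scale invariant power $|u|^{4/(N-2)}u$. Duyckaerts, Kenig and Merle proved the conjecture for radial solutions when $N=3$ \cite{DKM13}, and then in all odd dimensions \cite{DKM23}. Jendrej and Lawrie \cite{JL} treated radial solutions in every dimension $N\geq4$. Without symmetry, a decomposition along one sequence of times was obtained in \cite{DJKM}. Recently Chen, Holmer and Shen \cite[Theorem 2.4]{CHS} obtained it for $N=3$ along a subsequence of any sequence of times, with fixed velocities. They also showed that the profiles may depend on the subsequence \cite{CHS5}.

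These results rest on the scale invariance, which provides monotone quantities, and in the radial case on the knowledge of all stationary solutions. Neither is available for \eqref{NLW}. For general nonlinearities, the known results separate a free wave from a localized part: see Tao \cite{Tao} for Schr\"odinger equations in high dimensions, and Mavrogiannis, Soffer and Wu \cite{MSW} for wave equations. Whether this part consists of solitons, rather than breathers, is stated as an open problem in \cite{MSW}. Our main result answers this question for \eqref{NLW}.

\begin{theo}\label{T1}
Let $u$ be a solution of \eqref{NLW} on $[0,\infty)$ such that
\begin{equation}\label{bound}
\sup_t\|\vec u(t)\|_{H^s\times H^{s-1}}<\infty .
\end{equation}
Then there exist a free wave $v_L$, a finite (possibly empty) set $\mathsf V\subset\{|\ell|<1\}$ and numbers $E_\ell>0$, $\ell\in\mathsf V$, with the following property. Every sequence $t_n\to+\infty$ has a subsequence along which
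\begin{equation}\label{resol}
\Big\|\vec u(t_n)-\vec v_L(t_n)-\sum_{j=1}^J\vec Q^j_{\ell_j}(0,\cdot-x_{j,n})\Big\|_{\HHH}\longrightarrow0,
\end{equation}
where $J\geq 0$, $Q^j\in\Sigma$, $\ell_j\in\mathsf V$ and
$$\frac{x_{j,n}}{t_n}\to\ell_j,\qquad |x_{i,n}-x_{j,n}|\to\infty\ \ (i\neq j),\qquad\sum_{\ell_j=\ell}E(\vec Q^j_{\ell_j})=E_\ell\ \ (\ell\in\mathsf V).$$
If the bounded subsets of $\Sigma$ are finite modulo translations, then \eqref{resol} holds as $t\to+\infty$, with fixed $J$, $Q^j$, $\ell_j$ and suitable centers $x_j(t)$.
\end{theo}

The proof also rules out breathers, and elastic collisions between solitons that have the same asymptotic velocity.

\begin{theo}\label{T2}
Let $u$ be a solution of \eqref{NLW} on $\RR$ satisfying \eqref{bound}. Assume that for some $|\ell|<1$ and all $\eps>0$,
$$\lim_{t\to\pm\infty}\int_{|x-t\ell|>\eps|t|}|\nabla_{t,x}u|^2+|u|^{\frac{2N}{N-2}}\,dx=0.$$
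Then $u=0$, or $u=Q_\ell$ for some $Q\in\Sigma$.
\end{theo}

Let us state the limits of these results. They do not cover the energy-critical power, so they do not contain those of \cite{DKM23}. The bound \eqref{bound} is an assumption, and it is stronger than a bound in $\HHH$. Theorem \ref{T2} cannot be extended to distinct velocities in this generality, since the solitons of two uncoupled equations collide elastically.

We follow the strategy proposed in \cite{DKM23}, which is to deduce the resolution from a rigidity theorem for non-radiative solutions. The ingredients are different. The conservation laws are encoded in a potential, the analog of Airy's stress function. We show that it is convex up to a sublinear error, by touching it from above as in the theory of viscosity solutions \cite{ALL}. This plays the role of the convexity arguments of Graf \cite{Graf} and Derezi\'nski \cite{Der} in many-body scattering. It implies that any limit of translates of $u$ is concentrated near finitely many curves, its \emph{cores}, which move by $O(T^\theta)$, $\theta<1$, in time $T$ in a suitable frame.

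Such a limit does not radiate. Its multipole moments are therefore polynomials in $t$, a phenomenon known in the radial case from \cite{KLLS,CDKM}. On the other hand, the moments created by finitely many cores satisfy a linear recurrence whose roots give their positions, as in Prony's method. If these positions are of size $t^\beta$, changing $t$ into $-t$ multiplies them by $e^{i\pi\beta}$. Since they are real, $0<\beta<1$ is impossible. Thus all moments are constant, and we conclude by unique continuation from infinity, with a Carleman estimate of the type of Alexakis and Shao \cite{AS}.

The outline of the paper is as follows. Section \ref{S2} contains preliminaries, including the double Duhamel argument of \cite{Tao}. Section \ref{S3} proves the confinement of the profiles. In Section \ref{S4} we show that a confined non-radiative solution varies slowly away from its cores, and we expand it at infinity. In Section \ref{S5} we prove that the expansion does not depend on time. Section \ref{S6} concludes the proofs. Three linear facts are gathered in the appendix.

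\section{Preliminaries}\label{S2}
\subsection{Notations}
We write $X=(t,x)$, $r=|x|$, $\Box=\partial_t^2-\Delta$, $2^*=\frac{2N}{N-2}\leq3$ and $\langle a\rangle=(1+|a|^2)^{1/2}$. We denote by $F$ the nonlinear term of the solution under consideration, by $S_L(t)$ the free group on $\HHH$, and we let $K(t)=\sin(t|\nabla|)/|\nabla|$.

For $I=[0,\infty)$ or $I=\RR$, $\BBB(I)$ is the set of solutions on $I$ for which the supremum in \eqref{bound} is at most a fixed number. Constants may depend on this number. The elements of $\BBB(I)$ are uniformly bounded and uniformly H\"older continuous in $(t,x)$.

\subsection{Cauchy theory and dispersion}
We may assume that $G$ has compact support. Then $f$ is globally Lipschitz and $|G(u)|\lesssim|u|^{2^*}$. By conservation of the energy and Sobolev's inequality, a solution in $H^1\times L^2$ that is small in $\HHH$ at one time is small in $\HHH$ at all times. Truncating the data and using finite speed of propagation, we obtain for $u\in\BBB(I)$
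\begin{equation}\label{ext}
\lim_{R\to\infty}\sup_{t\in I}\int_{|x|>R+|t|}|\nabla_{t,x}u|^2+|u|^{2^*}\,dx=0 .
\end{equation}

Let $(\chi_a)_{a\in\ZZ^N}$ be a partition of unity by translates, with $\chi_a\in C_0^\infty(B_a)$ and $B_a$ a ball of fixed radius centered at $a$. Let $|g|_q$ be the $\ell^q$ norm of $(\|\chi_ag\|_{H^s})_a$. Moser's estimate gives, for bounded $u$ and $k>N/2$,
\begin{equation}\label{moser}
\|\chi_af(u)\|_{H^k}\lesssim_k\|u\|^2_{L^\infty(B_a)}\|u\|_{H^k(B_a)} .
\end{equation}
In particular $|F(t)|_1\lesssim1$ on $\BBB(I)$. The standard dispersive estimates \cite{GV} and interpolation yield, for any $s>N/2$ and $1\leq q\leq2$,
\begin{equation}\label{disp}
\begin{gathered}
\|K(t)g\|_{L^\infty}\lesssim\langle t\rangle^{-(N-1)(\frac1q-\frac12)}|g|_q,\\
|\langle\cos(t|\nabla|)g,h\rangle|\lesssim\langle t\rangle^{-\frac{N-1}2}|g|_1|h|_1 .
\end{gathered}
\end{equation}
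We will often use that $\frac{N-1}2\geq\frac52$.

\subsection{Radiation term and profiles}
Let $u\in\BBB([0,\infty))$, and let $u_L$ be the free wave with the same data. The family
$$S_L(-t)\vec u(t)=\vec u(0)+\int_0^tS_L(-t')(0,F(t'))\,dt'$$
is bounded in $\HHH$ and converges in the sense of distributions by \eqref{disp}. Let $\vec v_L(0)$ be its weak limit and $v_L$ the corresponding free wave. Then
\begin{equation}\label{duh}
u(t)=u_L(t)+\int_0^tK(t-t')F(t')\,dt'=v_L(t)-\int_t^\infty K(t-t')F(t')\,dt' .
\end{equation}
Both free waves have their gradient in $H^{s-1}$, so they tend to $0$ in $L^\infty$ by density. By weak convergence, $\langle\vec u-\vec v_L,\vec u_L-\vec v_L\rangle_\HHH\to0$. Pairing the two Duhamel formulas, we deduce
\begin{equation}\label{double}
\|\vec u(t)-\vec v_L(t)\|_\HHH^2=-\iint_{0<t'<t<t''}\big\langle\cos((t''-t')|\nabla|)F(t'),F(t'')\big\rangle\,dt'dt''+o(1).
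\end{equation}
The integrand is $O(\langle t''-t'\rangle^{-5/2})$, which is integrable on $\{t'<t<t''\}$.

\begin{defi}
A solution $v\in\BBB(\RR)$ is \emph{non-radiative} if
\begin{equation}\label{NR}
v(t)=\int_{-\infty}^tK(t-t')F(t')\,dt'=-\int_t^\infty K(t-t')F(t')\,dt' .
\end{equation}
Equivalently, $S_L(-t)\vec v(t)\rightharpoonup0$ as $t\to\pm\infty$. A \emph{profile} of $u$ is a locally uniform limit of $u(t_n+\cdot,x_n+\cdot)$, where $t_n\to+\infty$.
\end{defi}

Every such sequence of translates has a subsequence converging to an element of $\BBB(\RR)$, locally in $C^0(H^{s'}\times H^{s'-1})$ for $s'<s$. By \eqref{duh} and dominated convergence, profiles are non-radiative. For a non-radiative $v$, the proof of \eqref{double} shows that $\|\vec v(0)\|^2_\HHH$ is given exactly by the same expression, integrated over $t'<0<t''$.

\begin{lemma}\label{Ldecay}
There exists $\delta_0>0$ such that any non-radiative $v\in\BBB(\RR)$ satisfies
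$$|v(X)|\lesssim\langle\operatorname{dist}(X,Z)\rangle^{-3/2},\qquad Z=\{|v|\geq\delta_0\}\subset\RR^{1+N}.$$
In particular $v=0$ if $Z$ is empty.
\end{lemma}
\begin{proof}
Let $S(\rho)\leq\delta_0$ be the supremum of $|v|$ at distance at least $\rho$ from $Z$. Assume that $\operatorname{dist}(X,Z)\geq4\rho$, with $\rho$ large. In \eqref{NR}, the times $t'<t-\rho$ contribute $O(\rho^{-3/2})$. For $t-\rho<t'<t$, only the $\chi_aF$ whose support meets $B(x,\rho)$ matter. By \eqref{moser} their sum has norm $|\cdot|_{5/4}\lesssim S(\rho)^{7/5}$, and the decay in \eqref{disp} is integrable for $q=5/4$. Hence $S(4\rho)\leq CS(\rho)^{7/5}+C\rho^{-3/2}$. We conclude by choosing $C\delta_0^{2/5}\leq1/16$.
\end{proof}

\section{Confinement of the profiles}\label{S3}
\subsection{An almost convex potential}
Let $u\in\BBB(I)$ and $\LLL=\frac12(|\nabla u|^2-|\partial_tu|^2)-G(u)$. The equation gives
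\begin{equation}\label{lag}
2\LLL=-\tfrac12\Box|u|^2+u\cdot f(u)-2G(u).
\end{equation}
Fix a unit vector $e$. By the local conservation of energy, there is a function $\Phi=\Phi_{u,e}(t,y)$ on $I\times\RR$ such that $\Phi(0,0)=0$ and
$$\partial_y\Phi=\int_{e\cdot x<y}\en\,dx,\qquad\partial_t\Phi=\int_{e\cdot x<y}\partial_tu\cdot\partial_eu\,dx .$$
It is Lipschitz, uniformly in $u$ and $e$. Using also the local conservation of momentum, we find
\begin{equation}\label{hess}
(a\partial_t+b\partial_y)^2\Phi=\int_{e\cdot x=y}|a\partial_eu+b\partial_tu|^2+(b^2-a^2)\LLL .
\end{equation}
Thus $\Phi$ is convex in the two null directions. A segment of $I\times\RR$ is called \emph{admissible} if $I=\RR$, or if it is parallel to $(1,b)$ for some $|b|\leq2$.

\begin{lemma}\label{Lconvex}
There exist $\theta\in(0,1)$ and $C>0$ such that, on any admissible segment of length $T\geq1$, $\Phi$ exceeds its affine interpolation between the endpoints by at most $CT^\theta$.
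\end{lemma}
\begin{proof}
Use orthonormal coordinates $(\sigma,\nu)$ in which the segment is $[0,T]\times\{0\}$. Subtract an affine function of $\sigma$, so that $\Phi$ vanishes at the endpoints. Let $A\lesssim T$ be the maximum of $\Phi$ on the segment; we may assume that $A$ is large. Let $R=A^{2/5}$, and let $\Phi_R$ be the convolution of $\Phi$ with a mollifier $\varphi^2$ supported in the disc of radius $R$, with $\varphi$ smooth.

\stp{1}{Touching from above} For a small constant $c_0$, consider
$$\Phi_R-\frac{\nu^2}{c_0^2A}-\frac{A\sigma(T-\sigma)}{T^2}\quad\text{on}\quad[10c_0A,T-10c_0A]\times[-c_0A,c_0A].$$
The $R$-neighborhood of this rectangle lies in $I\times\RR$. The function is uniformly Lipschitz, is at most $A/4$ on the boundary, and exceeds $A/2$ somewhere. So it reaches its maximum at a point $P$ at distance $\gtrsim A$ from the boundary, and
\begin{equation}\label{touch}
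\partial_\sigma^2\Phi_R(P)\leq-2A/T^2 .
\end{equation}
Let $h$ be $\Phi_R$ minus its tangent plane at $P$. On the square of side $40R$ centered at $P$, with null edges, we have $h\leq CR^2/A$. Since $h$ is convex in the null directions, its mean on this square is nonnegative. Hence $\int|h|\lesssim R^4/A$ there. Testing \eqref{hess}, with $a=\pm b$, against a cutoff function, we obtain
\begin{equation}\label{slab}
\iint_{|(t,e\cdot x)-P|\leq5R}|\partial_tu|^2+|\partial_eu|^2\,dxdt\lesssim R^2/A=A^{-1/5}.
\end{equation}

\stp{2}{The Lagrangian is negligible} Apply the one-dimensional Gagliardo--Nirenberg inequality on segments of length $R$ parallel to $e$. By \eqref{slab} and the $L^2$ bound, $\iint|u|^2\lesssim R^{-1}+A^{-1/10}$ on every unit ball of the region $\{|(t,e\cdot x)-P|\leq2R\}$. By H\"older continuity, $|u|\lesssim A^{-c}$ in this region. Here and below $c>0$ may change from line to line.

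Center $\varphi$ at $P$, and let $\mathsf M(g)=\iint\varphi^2(t,e\cdot x)g\,dxdt$. By H\"older's and Sobolev's inequalities,
$$\mathsf M(|u|^4)\lesssim A^{-c}\int\|\varphi u\|^2_{L^{2^*}}\|u\|_{L^2}^{4/N}dt\lesssim A^{-c}\big(\mathsf M(|\nabla u|^2)+R^{-3}\big).$$
By \eqref{lag}, $|\mathsf M(\LLL)|\lesssim R^{-3}+\mathsf M(|u|^4)$, and by \eqref{slab}, $\mathsf M(|\partial_tu|^2)\lesssim A^{-1}$. Since $|\nabla u|^2=|\partial_tu|^2+2\LLL+2G$ and $R^{-3}=A^{-6/5}$, we get first $\mathsf M(|\nabla u|^2)\lesssim A^{-1}$, and then $|\mathsf M(\LLL)|\lesssim A^{-1-c}$. By \eqref{hess}, $\partial_\sigma^2\Phi_R(P)\geq-CA^{-1-c}$. Comparing with \eqref{touch} gives $A^{2+c}\lesssim T^2$.
\end{proof}

Let $1\leq|V|\leq 3$ and $1\leq\tau\leq\tau'$, and assume that $[P,P+\tau'V]$ is admissible. Applying the lemma on dyadic scales, we obtain
\begin{equation}\label{slope}
\frac{\Phi(P+\tau V)-\Phi(P)}{\tau}\leq\frac{\Phi(P+\tau'V)-\Phi(P)}{\tau'}+C\tau^{\theta-1}.
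\end{equation}

\subsection{Asymptotic velocities}
\begin{defi}
A solution $v\in\BBB(\RR)$ is \emph{confined with velocity $\ell$} if, for all $e$, $P$ and $\tau\geq1$,
\begin{equation}\label{conf}
|\Phi_{v,e}(P+\tau(1,e\cdot\ell))-\Phi_{v,e}(P)|\leq C\tau^\theta .
\end{equation}
\end{defi}

\begin{prop}\label{Pconf}
Let $u\in\BBB([0,\infty))$. The image of the measure $\en(t,x)dx$ by $x\mapsto x/t$ converges weakly as $t\to+\infty$. If $v$ is the profile of $u$ along $(t_n,x_n)$, and $x_n/t_n\to\ell$ with $|\ell|\leq1$, then $v$ is confined with velocity $\ell$.
\end{prop}
\begin{proof}
By \eqref{slope}, $\Phi(t,tb)/t$ has a limit $\Phi_\infty(b)$ for $|b|\leq2$. Its second derivative in $b$ is the projection of the image measure on the direction $e$. These measures are bounded, and by \eqref{ext} they concentrate on the closed unit ball. So all their weak limits have the same projections, and they converge.

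Let $V=(1,e\cdot\ell)$ and $P_n=(t_n,e\cdot x_n)+P$. Use \eqref{slope} with $\tau'=t_n/2$, from $P_n$ in the direction $V$, and from $P_n+\tau V$ in the direction $-V$. This gives
$$\limsup_n|\Phi(P_n+\tau V)-\Phi(P_n)-\tau\Phi_\infty(e\cdot\ell)|\leq C\tau^\theta .$$
Let $D_n(e)$ be the difference between $\Phi(P_n+\tau V)-\Phi(P_n)$ and the same quantity at $P_n-(0,y)$, where $y>0$. Then $\limsup_n|D_n(e)|\leq2C\tau^\theta$.

Now $D_n(e)$ is the integral of $\partial_tu\cdot\partial_eu+(e\cdot\ell)\en$ over a slab orthogonal to $e$, during a bounded time. A point with $|x-x_n|\geq\rho$ lies in this slab only for a set of directions $e$ of measure $O(1/\rho)$. Hence $D_n$ converges in $L^1(S^{N-1})$ to the corresponding quantity for $v$. The latter is continuous in $e$, so it is bounded by $2C\tau^\theta$. Letting $y\to+\infty$ gives \eqref{conf}.
\end{proof}

\subsection{The cores of a confined solution}
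Let $E_\pm$ be the retarded and advanced fundamental solutions of $\Box$. We consider the following properties of a solution $v$ on $\RR^{1+N}$.
\begin{enumerate}
\item[(H1)] $v$ and all its derivatives are bounded, and $\int_{|Y-X|\leq\rho}|v|^2\,dY\lesssim\rho$ for all $X$ and $\rho\geq1$.
\item[(H2)] $\int v\varphi=\int F\,(E_\pm*\varphi)$ for both signs and all Schwartz functions $\varphi$.
\item[(H3)] There are curves $x_1,\dots,x_J$ with $|x_j(t)-x_j(t')|\lesssim\min(|t-t'|,|t-t'|^\theta)$ such that
$$|v(X)|\lesssim\langle d(X)\rangle^{-3/2},\qquad d(X):=\min_j|x-x_j(t)|.$$
\end{enumerate}
The last integral in (H2) converges by (H1), since $|E_\pm*\varphi|\lesssim\langle X\rangle^{-5/2}$. We call the curves $x_j$ the cores.

\begin{prop}\label{Pcores}
Let $v\in\BBB(\RR)$ be nonzero, non-radiative and confined with velocity $\ell$, $|\ell|\leq1$. Then $|\ell|<1$, and $v$ satisfies \textup{(H1)--(H3)} in the Lorentz frame of velocity $\ell$.
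\end{prop}
\begin{proof}
Let $\Psi(t,y)=\Phi_{v,e}(t,y+te\cdot\ell)$. By \eqref{conf},
\begin{equation}\label{conf2}
|\Psi(t,y)-\Psi(t',y)|\lesssim\langle t-t'\rangle^\theta .
\end{equation}

\stp{1}{The speed is less than one} Assume that $\ell=e_1$, and write $\nabla'=(\partial_2,\dots,\partial_N)$. Letting $y\to+\infty$ in \eqref{conf2} with $e=e_1$, we see that the following conserved quantity vanishes:
\begin{equation}\label{nullE}
\int\en+\partial_tv\cdot\partial_1v=\int\tfrac12|(\partial_t+\partial_1)v|^2+\tfrac12|\nabla'v|^2-G(v)=0 .
\end{equation}
Hence $\int\LLL=-\int\partial_tv\cdot(\partial_t+\partial_1)v$. Test $\partial_t^2\Psi$ against $T^{-1}\varphi(t/T)\chi(y/T)$, where $\varphi\geq0$ is supported in $[0,1]$ and $\chi$ is a cutoff equal to $1$ on $[-10,10]$. The result is $O(T^{\theta-1})$ by \eqref{conf2}. In view of \eqref{hess} and \eqref{ext}, the corresponding time averages of
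$$\int|(\partial_t+\partial_1)v|^2\qquad\text{and}\qquad\int|\partial_iv|^2-\LLL\quad(i\geq2)$$
tend to $0$. So $\|\nabla'v(t)\|_{L^2}$ takes arbitrarily small values. By \eqref{nullE} and the anisotropic Sobolev inequality,
$$\|\nabla'v\|_{L^2}^2\lesssim\int|v|^{2^*}\lesssim\|\partial_1v\|_{L^2}^{\frac2{N-2}}\|\nabla'v\|_{L^2}^{\frac{2(N-1)}{N-2}} .$$
Thus $v(t)=0$ for some $t$, and $\partial_tv(t)=0$ by \eqref{nullE}, a contradiction.

\stp{2}{Points of $Z$ are corners of $\Psi$} We claim that there is $\eps>0$ such that for all large $\rho$ and all $(t_0,x_0)\in Z$, with $y_0=e\cdot(x_0-t_0\ell)$,
\begin{equation}\label{corner}
\Psi(t_0,y_0+\rho)+\Psi(t_0,y_0-\rho)-2\Psi(t_0,y_0)\geq\eps\rho .
\end{equation}
Otherwise the left-hand side is at most $o(\rho)$ along a sequence with $\rho\to\infty$. By Lemma \ref{Lconvex} and \eqref{conf2}, $\Psi$ is then affine up to $o(\rho)$ on $\{|t-t_0|\leq\rho,\ |y-y_0|\leq\rho\}$.

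Write $y=e\cdot(x-t\ell)$. Testing \eqref{hess} in the null directions, we find $t_1$, with $|t_1-t_0|\leq\rho/20$, such that $\partial_ev(t_1)\to0$ in $L^2(|y-y_0|\leq0.9\rho)$. As in Step 2 of Lemma \ref{Lconvex}, $v(t_1)\to0$ uniformly on $\{|y-y_0|\leq0.8\rho\}$, so that $\int|G(v(t_1))|\to0$ on this set. Testing $\partial_y^2\Psi(t_1)$ now shows that $\nabla_{t,x}v(t_1)\to0$ in $L^2(|y-y_0|\leq0.6\rho)$.

Since $v$ is bounded in $L^2$, truncating $\vec v(t_1)$ outside $\{|y-y_0|\leq\rho/2\}$ gives data tending to $0$ in $\HHH$. By finite speed of propagation, $v(t_0)\to0$ in $L^{2^*}(B(x_0,1))$. This contradicts $|v(t_0,x_0)|\geq\delta_0$.

\stp{3}{Construction of the cores} Let $\Psi^*(t,q)=\sup_y(qy-\Psi(t,y))$ and $q_i=i\eps/4$. By \eqref{conf2}, the bounded set of $q$ where $\Psi^*$ is finite does not depend on $t$. When $q_i$ and $q_{i+1}$ are in this set, let
$$y_i(t)=\tfrac4\eps\big(\Psi^*(t,q_{i+1})-\Psi^*(t,q_i)\big).$$
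These finitely many functions satisfy $|y_i(t)-y_i(t')|\lesssim\langle t-t'\rangle^\theta$.

Fix $\rho$ so large that the error in \eqref{slope} is at most $\eps/4$ for $\tau=\rho$, and let $(t_0,x_0)\in Z$. By \eqref{corner} and \eqref{slope}, $\Psi^*(t_0,q)=qy_0-\Psi(t_0,y_0)+O(1)$ for all $q$ in a closed interval of length $\eps/2$. So $y_0=y_i(t_0)+O(1)$ for some $i$.

Do this for $e=e_1,\dots,e_N$ and take all combinations. Then $Z$ lies at bounded distance from finitely many curves $x=t\ell+h_j(t)$, with $|h_j(t)-h_j(t')|\lesssim\langle t-t'\rangle^\theta$. Mollifying at a large fixed scale, we can make $|h_j'|$ as small as we wish. With Lemma \ref{Ldecay}, this gives (H3) in the moving frame. The integral bound in (H1) follows from the $L^2$ bound, and (H2) from \eqref{NR}. Both are Lorentz invariant.

\stp{4}{Smoothness} We stay in the original frame. Assume that $v(t)$ is bounded in $H^k(B_a)$, uniformly in $t$ and $a$, for some $k\geq s$. Let $K^\sharp(t)$ be the high frequency part of $K(t)$. It maps $H^k$ to $H^{k+1}$. For $||x|-|t||\geq1$, its kernel and all derivatives of this kernel are $O(\langle x\rangle^{-\frac{N-1}2}\langle|x|-|t|\rangle^{-10})$. Therefore
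$$\|K^\sharp(t_0-t)F(t)\|_{H^{k+1}(B_a)}\lesssim\sum_{n\in\ZZ}\langle n\rangle^{-2}\|F(t)\|_{H^k(A_n)},$$
where $A_n$ is a shell of bounded width around $\{|x-a|=t_0-t+n\}$. Using \eqref{moser}, the bound $\sum_b\|v\|^2_{L^\infty(B_b)}\lesssim1$ and Lemma \ref{Ldecay},
$$\|F(t)\|_{H^k(A_n)}\lesssim\sum_j\big\langle t_0-t+n-|t\ell+h_j(t)-a|\big\rangle^{-3/2}.$$
The curves are uniformly timelike, so the integral in $t$ of the right-hand side is uniformly bounded. By \eqref{NR}, $v$ is bounded in $H^{k+1}(B_a)$. By induction and the equation, all derivatives of $v$ are bounded.
\end{proof}

\section{Non-radiative solutions away from the cores}\label{S4}
We now start the proof of the following rigidity result. It does not use that $f$ is a gradient.

\begin{theo}\label{T3}
A solution of \eqref{NLW} satisfying \textup{(H1)--(H3)} is independent of $t$.
\end{theo}

We fix such a solution $v$. We denote by $P_\omega$, $\omega\in2^\ZZ$, the Littlewood--Paley projections in the time variable, and by $\tilde P_\omega=p(D_t/\omega)$ fattened projections, so that $\tilde P_\omega P_\omega=P_\omega$.

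\subsection{High frequencies}
The next lemma shows in particular that two cores cannot exchange waves.

\begin{lemma}\label{Lhigh}
Let $\lambda=\max(1,1/\omega)$. For all $K$, $|P_\omega v(X)|\lesssim_K\langle d(X)/\lambda\rangle^{-K}$.
\end{lemma}
\begin{proof}
Let $d_1(X)\leq\dots\leq d_J(X)$ be the numbers $|x-x_j(t)|$ in increasing order. They are Lipschitz functions of $X$. Let $d_{J+1}=\infty$ and $b=3N$. As in Graf's construction \cite{Graf}, we give a larger neighborhood to a larger group of cores:
$$\Omega_\omega(R)=\bigcup_{k=1}^J\{d_k\leq\lambda R^{b^k}\},\qquad a(R)=\sup_\omega\sup_{X\notin\Omega_\omega(R)}|P_\omega v(X)|.$$
Let $\eta>0$ be small and $L=R^\eta$. We will prove that there is $c>0$, independent of $\eta$, such that for all $M$ and large $R$,
\begin{equation}\label{contract}
a(RL^2)\lesssim R^{-c}a(R)+R^{-M}.
\end{equation}
Since $a$ is bounded, iteration gives $a(R)\lesssim R^{-\gamma}$ for all $\gamma<c/(2\eta)$. As $\eta$ is arbitrary, the lemma follows. Below, the exponent in $L^C$ does not depend on $\eta$.

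Let $X\notin\Omega_\omega(RL^2)$. If $\omega\geq L$, then $P_\omega v=O(R^{-M})$ by smoothness. So we assume $1/\lambda\leq\omega\leq L/\lambda$. Let $\chi$ equal $1$ on $\Omega_\omega(2RL)$ and $0$ outside $\Omega_\omega(3RL)$, with $|\partial^\alpha\chi|\lesssim\lambda^{-|\alpha|}$. Let $\Gamma$ be given by Claim \ref{Cgreen}, where $\nu$ points from the core nearest to $X$ towards $x$, and let $\Gamma_\omega=\omega^{N-1}\Gamma(\omega\,\cdot)$.

The function $w=P_\omega v$ satisfies $w=\Gamma_\omega*P_\omega F$. The time slices of the support of $\chi$ have bounded measure, so we can integrate by parts and get $\Gamma_\omega*\Box(\chi w)=\tilde P_\omega(\chi w)$. This is $O(R^{-M})$ at $X$, which is at distance $\gtrsim\lambda R$ from that support. Thus
\begin{equation}\label{repr}
w(X)=\Gamma_\omega*\big((1-\chi)P_\omega F\big)(X)-\Gamma_\omega*\big([\Box,\chi]w\big)(X)+O(R^{-M}).
\end{equation}

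\stp{1}{The nonlinear term} Let $W$ be the convolution in time of $|v|^2$ with $(\lambda L)^{-1}\langle t/(\lambda L)\rangle^{-M_0}$. A core needs a time $\gtrsim d^{1/\theta}$ to travel a distance $d/2$. So if $M_0=M_0(\theta)$ is large, $W\lesssim d^{-3}$ where $d\geq\lambda L$. Also $\int_{|Y-X|\leq\rho}W\lesssim\rho$ by (H1).

Let $v^\flat=P_{\leq\omega/L}v$. Since $f$ vanishes to third order, $|\partial_t^jf(v^\flat)|\lesssim_jL^C(\omega/L)^jW$, and hence $|P_\omega f(v^\flat)|\lesssim R^{-M}W$. Next,
$$|f(v)-f(v^\flat)|\lesssim(|v|^2+|v^\flat|^2)|v-v^\flat|.$$
If $\omega'\geq\omega/L$, then $\Omega_{\omega'}(R)\subset\Omega_\omega(RL)$. So $|v-v^\flat|\lesssim a(R)\log(\lambda L)+R^{-M}$ outside $\Omega_\omega(RL)$. Altogether,
$$|(1-\chi)P_\omega F|\lesssim L^C\big(a(R)\log(\lambda L)+R^{-M}\big)W.$$
We split $\int|\Gamma_\omega(X-Y)|W(Y)\,dY$, $Y=(t',y)$, at $|y-x|=\lambda R^{c_0}$. By \eqref{Gam}, the outer part is $\lesssim L^C\lambda^{2-N}R^{-3c_0/2}$. In the inner part, $W(t',y)\lesssim\langle(t'-t)/\lambda\rangle^{M_0}(\lambda R)^{-3}$, so this part is $\lesssim L^C\lambda^2R^{Cc_0}(\lambda R)^{-3}$. Fixing $c_0$ small, we see that the first term of \eqref{repr} is bounded by the right-hand side of \eqref{contract}.

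\stp{2}{The commutator} We have $|w|\leq a(R)$ on the support of $\nabla_{t,x}\chi$. After an integration by parts, the second term of \eqref{repr} is at most
$$Ca(R)\lambda^{-2}\int_{\Omega_\omega(3RL)}\big(|\Gamma_\omega|+\lambda|\nabla_{t,x}\Gamma_\omega|\big)(X-Y)\,dY .$$
Let $d_k(Y)\leq\lambda(3RL)^{b^k}$ and $D=|x-y|$. By \eqref{Gam}, the points with $|t-t'|\geq2D$ contribute $O(R^{-M})$. The points with $D\geq\lambda R^{2Nb^k}$ contribute
$$\lesssim a(R)L^C(3RL)^{Nb^k}R^{-3Nb^k}\lesssim R^{-1}a(R).$$
Consider a remaining point $Y$. At time $t$, there are $k$ cores in $B(y,\rho)$, where $\rho=\lambda(3RL)^{b^k}+CD^\theta$. Since $D+\rho<\lambda R^{b^{k+1}}<d_{k+1}(X)$, these are the $k$ cores nearest to $X$. Moreover $D+\rho\geq d_k(X)>\lambda(RL^2)^{b^k}$, which forces $\rho=o(D)$. Hence $x-y$ makes a small angle with $\nu$. In these directions $\Gamma$ is rapidly decreasing, so the remaining points contribute $O(R^{-M})$. This proves \eqref{contract}.
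\end{proof}

\subsection{Wavelengths comparable to the distance to the cores}
\begin{lemma}\label{Lmid}
For all $K$ there exists $\eta>0$ such that $|P_\omega v(X)|\lesssim d(X)^{-K}$ whenever $d(X)\geq1$ and $\omega\geq d(X)^{-1-\eta}$.
\end{lemma}
\begin{proof}
Let $\gamma(\eta)$ be the supremum of the exponents $K$ for which this bound holds. Assume that its monotone limit $\gamma_0$ as $\eta\to0$ is finite. Using Lemma \ref{Lhigh}, we find sequences $X_n$ and $\omega=\omega_n$ such that
$$D:=d(X_n)\to\infty,\qquad\omega=D^{-1+o(1)},\qquad|P_\omega v(X_n)|\geq D^{-\gamma_0-o(1)}.$$
We work in the variables of $w(X)=(P_\omega v)(X_n+DX)$. After extraction, there are $\beta>0$ and points $y_i$, depending on $n$, with the following properties. The numbers $|y_i|$ and $|y_i-y_j|$, $i\neq j$, are all $D^{o(1)}$. For $|t|\leq2D^\beta$, each core stays within $D^{-\beta}$ of some $y_i$, or outside $B(0,D^\beta)$. Here we used (H3).

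Fix $\sigma\ll\beta$, then $M$ large, then $\eps\ll\sigma$. Let $\psi_\tau$ be given by Claim \ref{Cherm} with $y_0=0$ and $\rho=D^\eps$, and let
$$\psi(t,x)=\frac1{2\pi}\int e^{-it\tau}p\Big(\frac\tau{\omega D}\Big)\psi_\tau(x)\,d\tau .$$
Then $|\psi|+|\nabla\psi|\lesssim D^{C_M\eps}\langle t\rangle^{-M-1}(1+|x|^{1-N})$ on $B(0,2D^\eps)$, and $\psi$ gains a factor $|x-y_i|^M$ near $y_i$. If $\chi(x)$ is a cutoff equal to $1$ on $B(0,D^\eps)$ and supported in $B(0,2D^\eps)$,
$$w(0)=\iint\psi\,\Box(\chi w)=\iint\psi\,\big(\chi D^2P_\omega F-[\Delta,\chi]w\big).$$
The times $|t|\geq D^\beta$ and the cylinders $|x-y_i|\leq D^{-\sigma}$ contribute $O(D^{2-\sigma M+C_M\eps})$. The rest of the commutator term is smaller than any power of $D$ by Lemma \ref{Lhigh}.

Elsewhere $d\gtrsim D^{1-\sigma}$. There we compare $f(v)$ with $f(P_{\leq\omega D^{-\sigma}}v)$, as in Step 1 above. The frequencies $\omega'\geq\omega D^{-\sigma}$ satisfy $\omega'\geq d^{-1-4\sigma}$, so that $|P_\omega F|\leq D^{-(1-\sigma)(3+\gamma(4\sigma))+o(1)}$. Letting $\eps\to0$, with $M$ large, we get
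$$-\gamma_0\leq2-(1-\sigma)(3+\gamma(4\sigma)).$$
As $\sigma\to0$ this gives $-\gamma_0\leq-\gamma_0-1$, a contradiction.
\end{proof}

\begin{corol}\label{Cslow}
For all $K$ there exists $\eta_K>0$ such that for all $i\geq0$, on $\{d\geq1\}$,
$$|\partial_t^iv|\lesssim_{i,K}d^{-i}\big(d^{-3/2-i\eta_K}+d^{-K}\big).$$
In particular $|\partial_t^iv|\lesssim d^{-3/2-i}$.
\end{corol}
\begin{proof}
For small $\eta_K$, $d$ varies by $o(d)$ in time $d^{1+2\eta_K}$. The frequencies below $d^{-1-\eta_K}$ therefore give the first term. We use Lemma \ref{Lmid}, with exponent $K+2$, up to the frequency $d^{-1+1/(i+1)}$. Above it, we use Lemma \ref{Lhigh} and the smoothness of $v$.
\end{proof}

\subsection{Expansion at infinity}
A \emph{term of type $(j,k)$} is a function $t^jr^{-k}c(\log r,x/r)$, where $j\geq0$ and $k$ are integers and $c$ is a polynomial with values in $\RR^m$.

\begin{lemma}\label{Lexp}
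There is a formal sum $\VVV=\sum V_{jk}$ of nonzero terms of distinct types $(j,k)$, with $k-j\geq2$, with the following property. For each $K$, the sum $\VVV_K$ of the terms with $k-j\leq K$ is finite, and
\begin{equation}\label{expinf}
|\partial_t^i(v-\VVV_K)|\lesssim_{i,K}r^{-i-K}\qquad\text{for $|t|\leq2r$, $r$ large}.
\end{equation}
Moreover $\VVV$ is a formal solution: if $f$ is replaced by its Taylor series,
\begin{equation}\label{formal}
\Delta V_{jk}=\partial_t^2V_{j+2,k+2}-[f(\VVV)]_{j,k+2}\qquad\text{for all }(j,k).
\end{equation}
\end{lemma}
\begin{proof}
Let $w_j=\partial_t^jv(0,\cdot)$. We show that for arbitrarily large $K$, each $w_j$ is a finite sum of terms $r^{-k}c(\log r,x/r)$, up to $O(r^{-j-K})$. For $K=3/2$ this holds with empty sums. Assume that it holds for $K$, and let $K'\in(K+\frac12,K+1)$ be a non-integer. By Taylor's formula, $\partial_t^jF(0,\cdot)$ has such an expansion up to $O(r^{-j-K-3})$. By Corollary \ref{Cslow}, $w_j=O(r^{-j-K'})$ for large $j$. Since $\Delta w_j=w_{j+2}-\partial_t^jF(0,\cdot)$, Claim \ref{Clap} and a descending induction on $j$ give the expansions to order $K'$.

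These expansions are unique, and they define $\VVV$. The equations for $w_j$ give \eqref{formal}. Finally, \eqref{expinf} follows from Taylor's formula in $t$ at a high order. The remainder is controlled by Corollary \ref{Cslow}, since $d\approx r$ in this region.
\end{proof}

\section{Reduction to a linear recurrence}\label{S5}
In this section we prove:
\begin{prop}\label{Pstatic}
All the terms of $\VVV$ have $j=0$.
\end{prop}
We will show that $\VVV$ still describes $v$ for $r=|t|^\beta$, for every $\beta>0$.

\subsection{Setting of the proof}
Choose $T=T_n\to\infty$ such that the numbers $\log_T\langle x_j(\pm T)\rangle$ and $\log_T\langle x_i(\pm T)-x_j(\pm T)\rangle$ converge. Let $\mathcal S\subset(0,\theta]$ be the finite set of positive limits of $\log_T\langle x_j(\pm T)\rangle$. For a function $z(t,x)$ and $\beta\in(0,1]$, define
$$[z]_\beta=\lim_{\sigma\to0}\limsup_{n\to\infty}\ \log_T\sup\big\{|z(X)|:\ t=\pm T,\ T^{\beta-\sigma}\leq r\leq T^{\beta+\sigma},\ d(X)\geq T^{\beta-\sigma}\big\}.$$
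The \emph{exponent} of $V_{jk}$ at $\beta$ is $e_{jk}(\beta)=j-\beta k$. The letter $U$ will denote a finite partial sum of $\VVV$. Terms with the same exponent have distinct $k$, so they cannot cancel. Thus
\begin{equation}\label{indep}
[U]_\beta\text{ is the largest exponent in }U,\qquad\text{whereas}\quad[v]_\beta\leq-\tfrac32\beta .
\end{equation}

\begin{defi}
The expansion is \emph{valid at $\beta$} if two conditions hold for every real $\mu$. First, only finitely many terms have $e_{jk}(\beta)>\mu$. Second, $[r^i\partial_t^i(v-U)]_\beta\leq\mu$ for all $i$, whenever $U$ contains these terms.
\end{defi}

The expansion is valid at $1$. Indeed, the proof of \eqref{expinf} applies for $r=T^{1-o(1)}$ with a loss $T^{o(1)}$.

Let $\kappa=5/4$ and $\mathcal R=\Box U-f(U)$. The functions $z_i=\partial_t^i(v-U)$ solve, at fixed time, the elliptic system
\begin{equation}\label{system}
\Delta z_i=z_{i+2}-\partial_t^i\big(f(v)-f(U)\big)+\partial_t^i\mathcal R .
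\end{equation}
Assume that all the terms of $U$ have exponent at most $-\kappa\beta$. By Taylor's formula, $r^2\mathcal R$ is then a finite sum of terms, up to an arbitrarily high power of $1/T$. Each time derivative gains a factor $1/T$. We have the following three bounds on the exponents of these terms.
\begin{enumerate}
\item[(R1)] They are at most $-\kappa\beta$.
\item[(R2)] They are at most $\mu$, if the terms of $\VVV-U$ have exponent at most $\mu\leq-\kappa\beta$.
\item[(R3)] Assume that all the terms of $\VVV$ have exponent at most $-\kappa\beta$, and let
$$e^*=\lim_{L\to\infty}\sup_{k>L}e_{jk}(\beta)\in[-\infty,0),\qquad \mu>e^*.$$
If $U=\sum_{k\leq L}V_{jk}$ and $L$ is large, they are at most $\mu-\min(\beta/2,2-2\beta)$.
\end{enumerate}
Indeed, (R1) is immediate. (R2) follows from the formal identity $\mathcal R=f(\VVV)-f(U)-\Box(\VVV-U)$. For (R3), we first note that for large $L$,
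\begin{equation}\label{products}
\text{any product in $[f(\VVV)]_{j,k+2}$, with $k>L$, satisfies }j-\beta k\leq\mu-\beta/2 .
\end{equation}
This is clear if the product has many factors. Otherwise one factor has a large $k$, hence an exponent at most $\mu$, and at least two other factors have exponent at most $-\kappa\beta$. The types $(j,k+2)$ with $k>L$ occur in $\mathcal R$ only through $f(U)$, so \eqref{products} bounds them. For $k\leq L$ we use the formal identity, to which $\Delta(\VVV-U)$ does not contribute.

\subsection{Scales without cores}
\begin{lemma}\label{Lclean}
Let $0\leq\beta_1<\beta_0\leq1$, with $(\beta_1,\beta_0)\cap\mathcal S=\emptyset$. Assume that the expansion is valid at $\beta_0$. Then for all $\beta\in(\beta_1,\beta_0)$, it is valid at $\beta$, and $e_{jk}(\beta)\leq-\kappa\beta$ for all the terms.
\end{lemma}
\begin{proof}
\stp{1}{Convexity} Let $\beta_*\in(\beta_1,\beta_0)$. Assume that the terms of $U$ have exponent at most $-\kappa\beta$ for $\beta\in[\beta_*,\beta_0]$, and that the other terms have exponent at most $\mu\leq-\kappa\beta_0$ at $\beta_0$. Let $\phi$ be the affine function with $\phi(\beta_*)=-\kappa\beta_*$ and $\phi(\beta_0)=\mu$. We claim that
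\begin{equation}\label{chord}
[r^iz_i]_\beta\leq\phi(\beta),\qquad\beta_*<\beta<\beta_0,\quad i\geq0.
\end{equation}
Choose $\gamma\notin\ZZ$ and a power $B$ of $T$ such that the exponent of $Br^{-\gamma}$ is slightly larger than $\phi$ on $[\beta_*,\beta_0]$. We work on the annulus $T^{\beta_*}\leq r\leq T^{\beta_0-\sigma}$, where $d\approx r$, and we let $A_i=\sup r^{\gamma+i}|z_i|$.

Near the inner boundary, $r^{\gamma+i}|z_i|\lesssim B$ by the bounds on $v$ and $U$. The same holds near the outer boundary for small $\sigma$, by the validity at $\beta_0$. If $I$ is large, $A_{I+1}+A_{I+2}\lesssim B$ by Corollary \ref{Cslow}, since $U$ is a polynomial in $t$. Exponents are affine in $\beta$, so (R1) at $\beta_*$ and (R2) at $\beta_0$ give $r^{\gamma+i+2}|\partial_t^i\mathcal R|\lesssim B$.

We apply Claim \ref{Clap} to $z_i$ times a cutoff, using interior elliptic estimates for the commutator. By \eqref{system},
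$$A_i\lesssim B+A_{i+2}+T^{-\beta_*/4}\sum_{l\leq i}A_l,\qquad i\leq I.$$
Hence $A_i\lesssim B$, which proves \eqref{chord}.

\stp{2}{Conclusion} By \eqref{indep} and the validity at $\beta_0$, all the terms satisfy $e_{jk}(\beta_0)\leq-\frac32\beta_0$. So $e_{jk}(\beta)+\kappa\beta$ is decreasing in $\beta$ and vanishes at $\beta_{jk}=j/(k-\kappa)<\beta_0$.

Assume that $\beta_{jk}>\beta_1$ for some term. Let $U$ be the sum of the terms whose exponent at $\beta_0$ is at least that of this term. The other terms have exponents at most some strictly smaller $\mu$. Let $\beta_*$ be the largest $\beta_{jk}$ in $U$, so that Step 1 applies. A term with $\beta_{jk}=\beta_*$ has $e_{jk}(\beta_*)=\phi(\beta_*)$ and $e_{jk}(\beta_0)>\phi(\beta_0)$. For $\beta$ slightly larger than $\beta_*$, we get
$$[U]_\beta\geq e_{jk}(\beta)>\max\big(\phi(\beta),-\tfrac32\beta\big)\geq\max\big([v-U]_\beta,[v]_\beta\big),$$
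which is absurd. Thus $e_{jk}(\beta)\leq-\kappa\beta$ for all $\beta>\beta_1$.

The finiteness condition at $\beta$ now follows by interpolation between $\beta_0$ and some $\beta_*\in(\beta_1,\beta)$. The second condition follows from \eqref{chord}, letting $\mu\to-\infty$.
\end{proof}

\subsection{Crossing the scale of a core}
\begin{lemma}\label{Lcross}
In Lemma \ref{Lclean}, assume that $\beta_1\in\mathcal S$. Then the expansion is valid at $\beta_1$.
\end{lemma}
\begin{proof}
Write $\beta=\beta_1\in(0,1)$. All the exponents at $\beta$ are at most $-\kappa\beta$. Let $e^*$ be as in (R3). We use the variable $y=x/T^\beta$. For each sign of $t$, there are points $y_1,y_2,\dots$, depending on $n$, whose norms and mutual distances are $T^{o(1)}$, with the following property. Each core is polynomially close to $0$ or to some $y_j$, or is polynomially far away.

\stp{1}{Bound on the remainder} Fix a large $K_0$, with $-K_0<e^*$ if $e^*$ is finite. Choose $K$ with $\beta K\geq2K_0+5$, let $\eta=\frac12\min(\beta\eta_K,1-\beta)$, and take $I$ with $K_0\leq I\eta\leq K_0+1$. By Corollary \ref{Cslow},
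$$[T^{i(\beta+\eta)}\partial_t^iv]_\beta\leq\begin{cases}-\kappa\beta&\text{if }i\leq I,\\-K_0&\text{if }i\in\{I+1,I+2\}.\end{cases}$$
The same bounds hold for any $U$. Let $c=\min(2\eta,\beta/2)$. Let $\mu=e^*+c/4$ if $e^*$ is finite, and $\mu=-K_0$ otherwise. Take $U$ as in (R3), with $L$ so large that the terms of $\VVV-U$ have exponent at most $\mu$.

Set $Z_i=T^{i(\beta+\eta)}z_i$ and $b=\max(\mu,[Z_0]_\beta,\dots,[Z_{I+2}]_\beta)$. By \eqref{system} and (R3),
\begin{equation}\label{almost}
[\Delta_yZ_i]_\beta\leq b-c,\qquad i\leq I.
\end{equation}
Fix $\sigma$ so small that $|\Delta_yZ_i|\lesssim T^{b-3c/4}$ at the points of $B(0,T^\sigma)$ at distance at least $T^{-\sigma}$ from $0$ and from the $y_j$. Let $\chi_{\rm in}$ be a cutoff that vanishes on these small balls and equals $1$ outside the doubled balls. Then fix a large $M$. For $\eps\ll\sigma$, let $\chi_\eps$ be a radial cutoff equal to $1$ on $B(0,T^\eps)$ and supported in $B(0,2T^\eps)$.

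The expansion is valid at $\beta+\eps$, so $|Z_i|\lesssim T^{\mu+o(1)}$ on the support of $\nabla\chi_\eps$. Let $y_0\in B(0,T^\eps)$ be at distance at least $T^{-\eps}$ from $0$ and from the $y_j$. Test $\Delta(\chi_{\rm in}\chi_\eps Z_i)$ against the function $\psi_0$ of Claim \ref{Cherm}, with pole $y_0$ and with zeros at $0$ and at the $y_j$. The terms containing derivatives of $\chi_{\rm in}$ are $O(T^{C-\sigma M+C_M\eps})$, hence negligible. We obtain
$$|Z_i(y_0)|\lesssim T^{C_M\eps}\big(T^{\mu+o(1)}+T^{b-3c/4}\big),\qquad i\leq I.$$
Letting $\eps\to0$, we deduce that $b=\mu$.

If $e^*=-\infty$, then $K_0$ is arbitrary, and the expansion is valid at $\beta$. It remains to show that $e^*$ cannot be finite. We assume that it is.

\stp{2}{The recurrence} Call \emph{dominant} the terms of $\VVV-U$ with exponent larger than $e^*-c/3$. For such a term, $V_{j+2,k+2}$ would have an exponent larger than $\mu$, so it is zero. Also $[f(\VVV)]_{j,k+2}=0$ by \eqref{products}. By \eqref{formal}, a dominant term is harmonic in $x$:
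$$V_{jk}=t^jr^{-k}Y_{jk}(x/r),\qquad Y_{jk}\text{ a spherical harmonic of degree }l=k-N+2 .$$
Let $\zeta\in\mathbb C^N$ with $\zeta\cdot\zeta=0$, so that every polynomial in $\zeta\cdot y$ is harmonic. By Green's formula,
$$\int|y|^{-k}Y_{jk}(y/|y|)\,\Delta\big(\chi_\eps(\zeta\cdot y)^{l'}\big)\,dy=\begin{cases}A_{jk}(\zeta)&\text{if }l'=l,\\0&\text{otherwise,}\end{cases}$$
where $A_{jk}(\zeta)$ is a nonzero multiple, independent of $\eps$ and $T$, of $\int_{S^{N-1}}Y_{jk}(y)(\zeta\cdot y)^l$. The polynomial $A_{jk}$ does not vanish identically on the cone $\{\zeta\cdot\zeta=0\}$, because the $(\zeta\cdot y)^l$ span the spherical harmonics of degree $l$. Define
$$m_l^\pm=\sum_{\substack{V_{jk}\text{ dominant}\\k=l+N-2}}(\pm1)^j\,T^{e_{jk}(\beta)-e^*}A_{jk}(\zeta),\qquad p^\pm(z)=\prod_j(z-\zeta\cdot y_j^\pm)^M=\sum_{h=0}^{H}p^\pm_hz^h,$$
where $\pm$ is the sign of $t$, and the degree $H$ may depend on this sign.

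For $l\geq M$, test $\Delta(\chi_{\rm in}Z_0)$ against $\chi_\eps(\zeta\cdot y)^lp^\pm(\zeta\cdot y)$. This function vanishes to order $M$ at $0$ and at the $y_j^\pm$. So the result is $O(T^{\mu-3c/4+C_l\eps})$ by Step 1. On the other hand, integrating by parts gives an integral over $|y|\approx T^\eps$, where $Z_0$ can be replaced by its expansion. There the terms that are not dominant contribute $O(T^{e^*-c/3+C_l\eps})$. Since $\eps$ is arbitrary,
\begin{equation}\label{rec}
\sum_{h=0}^Hp_h^\pm m^\pm_{l+h}=O\big(T^{-c/3+o(1)}\big)\qquad\text{for each fixed }l\geq M .
\end{equation}

\stp{3}{Contradiction} After extraction, the directions $y_j^\pm/|y_j^\pm|$ converge, and each $y_j^\pm$ converges or tends to infinity. Let $\mathcal Y^\pm\subset\RR^N$ be the sets of finite limits. The cone $\{\zeta\cdot\zeta=0\}$ is irreducible and lies in no hyperplane. So we can choose $\zeta$ on it such that no $A_{jk}(\zeta)$ vanishes, $\zeta$ is orthogonal to none of the limit directions, and
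\begin{equation}\label{generic}
\zeta\cdot(y^--e^{i\pi\beta}y^+)\neq0\qquad\text{for all }y^-\in\mathcal Y^-,\ y^+\in\mathcal Y^+\setminus\{0\}.
\end{equation}
The vectors in \eqref{generic} are nonzero, because $y^\pm$ are real and $0<\beta<1$.

Let $\nu_l$ be the largest of the numbers $e_{jk}(\beta)-e^*$ appearing in $m_l^\pm$, with $\nu_l=-\infty$ if there is none. Then $|m_l^\pm|\approx T^{\nu_l}$, and a finite $\nu_l$ is larger than $-c/3$. By the definition of $e^*$, $\limsup_l\nu_l=0$. In particular \eqref{rec} forces $H\geq1$.

We have $|p_h^\pm|\leq T^{o(1)}$, $p^\pm_H=1$ and $|p^\pm_0|=T^{o(1)}$. Solving \eqref{rec} for its last term and for its first term, we get
$$\nu_{l+H}\leq\max(\nu_l,\dots,\nu_{l+H-1}),\qquad\nu_l\leq\max(\nu_{l+1},\dots,\nu_{l+H}).$$
So $\max(\nu_l,\dots,\nu_{l+H-1})$ does not depend on $l\geq M$, and it equals $0$. Hence each $m_l^+$, $l\geq M$, has a limit $a_l$, and $a_l\neq0$ for infinitely many $l$. A term with exponent $e^*$ has $j=e^*+\beta(l+N-2)$. Therefore
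$$m_l^-\longrightarrow e^{i\pi(e^*+\beta(N-2))}\,e^{i\pi\beta l}a_l .$$

After division by $\prod_j\langle y_j^\pm\rangle^M$, the polynomials $p^\pm$ converge to nonzero polynomials $p^\pm_\infty$ whose roots lie in $\zeta\cdot\mathcal Y^\pm$. By \eqref{rec}, the sequence $(a_l)_{l\geq M}$ satisfies the recurrences with characteristic polynomials $p^+_\infty(z)$ and $p^-_\infty(e^{i\pi\beta}z)$. Its minimal polynomial divides both, and has a nonzero root since $(a_l)$ is not eventually zero. This root is $\zeta\cdot y^+=e^{-i\pi\beta}\zeta\cdot y^-$ for some $y^\pm\in\mathcal Y^\pm$, contradicting \eqref{generic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pstatic}]
Starting from $\beta_0=1$, apply Lemmas \ref{Lclean} and \ref{Lcross} alternately. Since $\mathcal S$ is finite, we reach $\beta_1=0$. So every term satisfies $j\leq(k-\kappa)\beta$ for all small $\beta>0$, and $j=0$.
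\end{proof}

\section{End of the proof}\label{S6}
\subsection{Unique continuation from infinity}
\begin{proof}[Proof of Theorem \ref{T3}]
Let $w=\partial_tv$. By Proposition \ref{Pstatic}, \eqref{expinf} and interpolation, $w$ and its derivatives decay faster than any power on $\Omega=\{|x|>|t|\}$. On this set $|\Box w|\lesssim\langle X\rangle^{-3}|w|$.

Let $q=|x|^2-t^2=e^{2\sigma}$ and $S=t\partial_t+x\cdot\nabla+\frac{N-1}2$. Let $z=e^{\phi(\sigma)}w$, where $\phi'=a(2+\tanh(\sigma/2))$ and $a$ is large. Then
$$-qe^\phi\Box w=-q\Box z-2\phi'Sz+(\phi'^2-\phi'')z .$$
Multiply by $Sz$ and integrate over $\Omega$ with respect to $q^{-1}dX$. There are no boundary terms, since $z$ vanishes to high order on the cone and at infinity. We have $\int\Box z\cdot Sz\,dX=0$, and $S$ is antisymmetric for $q^{-1}dX$. Thus
$$\int\Big(2\phi'|Sz|^2+\big(\phi'\phi''-\tfrac12\phi'''\big)|z|^2\Big)\frac{dX}q\lesssim\int q\langle X\rangle^{-3}|z||Sz|\,\frac{dX}q .$$
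Now $\phi'\geq a$, $\phi'\phi''-\frac12\phi'''\gtrsim a^2e^{-|\sigma|}$ and $q\langle X\rangle^{-3}\leq e^{-|\sigma|}$. For large $a$ this forces $z=0$. So the Cauchy data of $w$ vanish at $t=0$. Since $\Box w=f'(v)w$, we conclude that $w=0$.
\end{proof}

Together with Proposition \ref{Pcores}, this shows that a nonzero, non-radiative element of $\BBB(\RR)$ confined with velocity $\ell$, $|\ell|\leq1$, is a soliton $Q_\ell$.

\subsection{Proof of Theorem \ref{T2}}
The energy of a free wave concentrates near the light cone, and that of $u$ near the line $x=t\ell$. Hence $S_L(-t)\vec u(t)\rightharpoonup0$, and $u$ is non-radiative. By assumption, $\nabla\Phi_{u,e}\to0$ along the rays $y=te\cdot\ell-\eps|t|$. Since $\Phi_{u,e}$ is Lipschitz, $\Phi_{u,e}(t,te\cdot\ell)=o(|t|)$. Letting $\tau'\to\infty$ in \eqref{slope}, with $V=\pm(1,e\cdot\ell)$, we obtain \eqref{conf}. The theorem follows.\qed

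\subsection{Proof of Theorem \ref{T1}}
If the profile of $u$ along $(t_n,x_n)$ is nonzero, then $|x_n|\leq t_n+O(1)$ by \eqref{ext}. By Proposition \ref{Pconf}, this profile is a soliton, and its velocity is $\lim x_n/t_n$. By Lemma \ref{Ldecay}, its maximum at time $0$ is at least $\delta_0$.

\stp{1}{Decomposition} Let $t_n\to+\infty$. Extracting subsequences, choose a maximal family of mutually diverging sequences $x_{j,n}$, $1\leq j\leq J$, such that $|u(t_n,x_{j,n})|\geq\delta_0/2$. The family is finite, by H\"older continuity and the $L^2$ bound. Let $v_j=Q^j_{\ell_j}$ be the corresponding profiles.

By maximality, the profile along any sequence diverging from all the $x_{j,n}$ is zero. So for each $\tau$, $u(t_n+\tau)$ is uniformly small outside large balls centered at the $x_{j,n}$. By \eqref{moser}, after decreasing $s$ slightly,
$$\Big|F(t_n+\tau)-\sum_jf(v_j)(\tau,\cdot-x_{j,n})\Big|_1\longrightarrow0 .$$
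We pass to the limit in \eqref{double} by dominated convergence. The cross terms disappear by finite speed of propagation, and we find
$$\|\vec u(t_n)-\vec v_L(t_n)\|^2_\HHH\longrightarrow\sum_j\|\vec v_j(0)\|_\HHH^2 .$$
Since $(\vec u-\vec v_L)(t_n,x_{j,n}+\cdot)\rightharpoonup\vec v_j(0)$, this implies \eqref{resol}.

\stp{2}{Velocities} Up to $o(1)$ in $L^1$, $\en(t_n)$ is the sum of $\frac12|\nabla_{t,x}v_L(t_n)|^2$ and of the energy densities of the solitons. So the limit measure of Proposition \ref{Pconf}, restricted to the open unit ball, is $\sum_jE(\vec v_j)\delta_{\ell_j}$. By the Pohozaev identities,
$$E(\vec Q_\ell)=\frac{\|\nabla Q\|_{L^2}^2}{N\sqrt{1-|\ell|^2}}>0 .$$
The limit measure does not depend on the sequence $t_n$. Its atoms in the open ball and their masses define $\mathsf V$ and the $E_\ell$.

\stp{3}{Fixed profiles} Under the last assumption of the theorem, only finitely many unordered lists $\mathsf c=(Q^j,\ell_j)_j$ can occur, modulo translations. For each of them, let
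$$\delta_{\mathsf c}(t)=\inf_{x_1,\dots,x_J}\Big\{\Big\|\vec u(t)-\vec v_L(t)-\sum_j\vec Q^j_{\ell_j}(0,\cdot-x_j)\Big\|_\HHH+\sum_{i\neq j}\frac1{|x_i-x_j|}\Big\}.$$
These functions are continuous, and their minimum tends to $0$ by Step 1. Two of them cannot tend to $0$ along the same sequence, since the list is determined by the weak limits of translates. By connectedness, one of them tends to $0$ as $t\to+\infty$.\qed

\appendix
\section{Some linear estimates}
For real $\tau\neq0$, let $R_\tau$ be the outgoing fundamental solution of $-\Delta-\tau^2$, with phase $e^{-i\tau|x|}$ at infinity. Let $R_0$ be the Newtonian kernel.

\begin{claim}\label{Cgreen}
Let $p\in C_0^\infty(\RR\setminus\{0\})$ and let $\nu$ be a unit vector. There is a kernel $\Gamma$ such that $\Box\Gamma=p(D_t)\delta$, and $p(D_t/\omega)v=\Gamma_\omega*F$ for all $\omega>0$ and all solutions $v$ satisfying \textup{(H1)} and \textup{(H2)}. For $|\alpha|\leq1$ and all $M$, uniformly in $\nu$,
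\begin{equation}\label{Gam}
|\partial^\alpha\Gamma(t,x)|\lesssim_M(1+|x|^{1-N})\langle x\rangle^{-\frac{N-1}2}\langle|t|-|x|\rangle^{-M}.
\end{equation}
Moreover $|\partial^\alpha\Gamma(X)|\lesssim_M\langle X\rangle^{-M}$ if $|x|\geq1$ and $x\cdot\nu\geq\frac34|x|$.
\end{claim}
\begin{proof}
We have $R_\tau-\overline{R_\tau}=c(\tau)\int_{S^{N-1}}e^{-i\tau\vartheta\cdot x}\,d\vartheta$, with $c$ smooth for $\tau\neq0$. Let $\chi(\vartheta)$ be smooth, equal to $1$ for $\vartheta\cdot\nu\geq\frac12$ and to $0$ for $\vartheta\cdot\nu\leq-\frac12$. Set
$$\Gamma(t,x)=\frac1{2\pi}\int e^{it\tau}p(\tau)\Big(R_\tau(x)-c(\tau)\int\chi(\vartheta)e^{-i\tau\vartheta\cdot x}\,d\vartheta\Big)d\tau=p(D_t)E_+-\psi .$$
Here $\psi$ is a free wave with Schwartz data. If $H(t)$ is a smooth step function, then $\psi=(E_+-E_-)*\Box(H\psi)$, and $\Box(H\psi)$ is a Schwartz function. So $\psi*F=0$ by (H2), and likewise for the dilates of $\psi$. This proves the representation formula.

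The bound \eqref{Gam} follows from stationary phase in $\vartheta$ and integration by parts in $\tau$. If $x\cdot\nu\geq\frac34|x|$, then $\chi=1$ near $x/|x|$ and $\chi=0$ near $-x/|x|$. The two terms in the parenthesis then have the same asymptotic expansion as $|x|\to\infty$. Their difference is rapidly decreasing, with all its derivatives.
\end{proof}

\begin{claim}\label{Cherm}
Let $\rho\geq2$, $|\tau|\leq\rho$, and let $y_0,\dots,y_h\in B(0,\rho)$ have mutual distances at least $1/\rho$. For all $M$ there is a solution $\psi_\tau$ of $(-\Delta-\tau^2)\psi_\tau=\delta_{y_0}$ vanishing to order $M$ at $y_1,\dots,y_h$. Each derivative of $\psi_\tau-R_\tau(\cdot-y_0)$ is $O(\rho^C)$ on $B(0,2\rho)$. This includes derivatives in $\tau$ if $|\tau|\geq1/\rho$. The constants depend only on $N$, $M$, $h$ and the order of the derivative.
\end{claim}
\begin{proof}
Start from $R_\tau(\cdot-y_0)$, and correct the Taylor expansion at each $y_i$, $i\geq 1$, one degree at a time. If a solution vanishes to order $l$ at $y_i$, its Taylor term of degree $l$ is harmonic. It is thus a combination of powers $(\zeta\cdot(x-y_i))^l$, where the $\zeta$ can be taken in any open subset of the cone $\{\zeta\cdot\zeta=0\}$. By compactness of the set of directions, we can require $|\zeta|=1$ and $|\zeta\cdot(y_i-y_j)|\gtrsim|y_i-y_j|$, with uniformly controlled coefficients.

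Choose a real unit vector $\nu$ with $\nu\cdot\zeta=0$, and subtract the same combination of the functions
$$e^{i\tau\nu\cdot(x-y_i)}\big(\zeta\cdot(x-y_i)\big)^l\prod_{j\neq0,i}\Big(\frac{\zeta\cdot(x-y_j)}{\zeta\cdot(y_i-y_j)}\Big)^M .$$
These solve the homogeneous equation and vanish to order $M$ at the other points $y_j$, $j\geq1$. The process stops after $Mh$ steps, each of which costs a power of $\rho$.
\end{proof}

\begin{claim}\label{Clap}
Let $\gamma\notin\ZZ$. Then $\|r^\gamma z\|_{L^\infty}\lesssim_\gamma\|r^{\gamma+2}\Delta z\|_{L^\infty}$ for $z\in C_0^\infty(\RR^N\setminus\{0\})$.

Let moreover $\gamma>0$. Assume that $w\to0$ at infinity, and that $\Delta w$ is a finite sum of terms $r^{-k}c(\log r,x/r)$ up to $O(r^{-\gamma-2})$. Then $w$ is such a sum up to $O(r^{-\gamma})$.
\end{claim}
\begin{proof}
This is classical. Subtract from the Newtonian kernel finitely many terms of its expansion in spherical harmonics. This gives a right inverse of $\Delta$ on $\RR^N\setminus\{0\}$, bounded from $r^{-\gamma-2}L^\infty$ to $r^{-\gamma}L^\infty$. The first assertion follows, since a harmonic function on $\RR^N\setminus\{0\}$ that is $O(r^{-\gamma})$ vanishes. For the second, note that each explicit term is the Laplacian of a term of the same form, and expand the remaining harmonic function in spherical harmonics.
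\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Alexakis and A. Shao, \emph{Global uniqueness theorems for linear and nonlinear waves}, J. Funct. Anal. 269 (2015).
\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).
\bibitem{BL} H. Berestycki and P.-L. Lions, \emph{Nonlinear scalar field equations I}, Arch. Rational Mech. Anal. 82 (1983).
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
\bibitem{CHS5} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243; \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
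\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{On classification of non-radiative solutions for various energy-critical wave equations}, Adv. Math. 434 (2023).
\bibitem{Der} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. 138 (1993).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DKM13} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Cambridge J. Math. 1 (2013).
\bibitem{DKM23} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).
\bibitem{GV} J. Ginibre and G. Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. 133 (1995).
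\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).
\bibitem{KLLS} C. Kenig, A. Lawrie, B. Liu and W. Schlag, \emph{Channels of energy for the linear radial wave equation}, Adv. Math. 285 (2015).
\bibitem{MSW} G. Mavrogiannis, A. Soffer and X. Wu, \emph{Decomposition of global solutions for a class of nonlinear wave equations}, arXiv:2409.05272.
\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).
\end{thebibliography}
\end{document}
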